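\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem{algorithm}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Minimax Rates for Errors-in-Variables Regression\\ without Side Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nonlinear regression function can be identified from the outcome and one mismeasured regressor, without replicates, instruments, or a known error law. How accurately it can be estimated has remained open, and the available nonparametric guarantees are logarithmic. This paper determines the minimax rate for a bounded regressor and ordinary smooth errors. Let the regression function and the design density have smoothness $\alpha$, and let the measurement error and the regression error have orders $\beta$ and $\gamma$. If $\gamma<\alpha+1/2$, the minimax squared risk has exact order $n^{-2\alpha/(2\alpha+2\beta+1)}$, as if the error laws were known. Otherwise it is $n^{-\alpha/(\beta+\gamma)}$ up to logarithms. The estimator inverts tests of linear moment restrictions.

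\medskip\noindent{\bf Keywords:} deconvolution, errors in variables, minimax rate, unknown error distribution.
\end{abstract}

\section{Introduction}

Regressors in economic data are often measured with error. Nonparametric corrections usually rely on information beyond the outcome and the mismeasured regressor. Fan and Truong (1993) assume that the error law is known, and derive the optimal rates in that case. Schennach (2004) and Delaigle, Hall and Meister (2008) use repeated measurements, and Schennach (2007) uses an instrument. Many data sets offer none of these. The researcher then observes only
\begin{equation}\label{eq:model}
W=X+U,\qquad Y=g(X)+V,
\end{equation}
where $X$, $U$ and $V$ are independent, and where $g$ and all three laws are unknown.

The literature on \eqref{eq:model} is mainly about identification. Reiers{\o}l (1950) treats linear $g$. Schennach and Hu (2013) show that $g$ is nonparametrically identified outside a small parametric family, and give estimation theory for parametric $g$. Gassiat, Le Corff and Leh\'ericy (2022) obtain identification from a general theorem on multivariate deconvolution with unknown noise. Capitao-Miniconi, Gassiat and Leh\'ericy (2023) use that theorem to estimate signals supported on low-dimensional sets, such as the graph of $g$. The last two papers leave the noise essentially unrestricted, and their rates are logarithmic. To our knowledge, no polynomial rate has been established for nonparametric $g$ in \eqref{eq:model}, even when the unknown errors are as benign as Laplace variables. The cost of having no side information is therefore unknown.

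This paper determines that cost. Suppose that $g$ and the density of $X$ have Sobolev smoothness $\alpha$, and that the characteristic functions of $U$ and $V$ decay no faster than $|s|^{-\beta}$ and $|t|^{-\gamma}$. Under a nonlinearity condition, the minimax squared risk for $g$ is
\[
n^{-2\alpha/(2\alpha+2\beta+1)}+n^{-\alpha/(\beta+\gamma)},
\]
up to a logarithmic factor in the second term only. The first term is the Fan--Truong rate. Hence knowledge of the error laws does not improve the rate when $\gamma<\alpha+1/2$, whereas the Fan--Truong rate is unattainable when $\gamma>\alpha+1/2$.

The argument has five steps. First, we write the model as moment restrictions that are linear in each unknown characteristic function. Second, we show that two different slopes of $g$ make these restrictions strong at every large frequency. Third, we invert a maximum-type test of the restrictions. Fourth, we use an accepted structure to build the weights for the next test, which enlarges by a fixed factor the range of frequencies at which both error laws are accurately known. Fifth, we prove a Lipschitz stability bound that turns this accuracy into a rate for $g$.

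The first step has a parallel in Kato, Sasaki and Ura (2018), and the third follows their use of test inversion. For two repeated measurements, they replace the identity of Kotlarski (1967), which divides by a characteristic function, with linear moment restrictions. They then invert a test as in Anderson and Rubin (1949) to obtain a confidence band for the latent density. Here there is no second measurement. The outcome plays that role through an unknown link, and the object of study is the rate of estimation.

Several other devices are borrowed. The entire-function argument for identification is that of Gassiat, Le Corff and Leh\'ericy (2022). Deriving stability from compactness and injectivity of a linearization is standard in inverse problems (e.g., Stefanov and Uhlmann, 2009), and so is continuation from low to high frequencies (e.g., Chen, 1997). Our second lower bound perturbs the signal and the error law together at high frequencies, as Neumann (1997) does for deconvolution with an error sample.

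Section \ref{sec:restrictions} introduces the restrictions and Section \ref{sec:construction} the estimator. Section \ref{sec:properties} gives the upper and lower bounds. Section \ref{sec:practical} discusses their scope, and Section \ref{sec:conclusion} concludes. The proofs are in the appendix.

\section{Linear Moment Restrictions}\label{sec:restrictions}

Write $\br{s}=1+|s|$, $\F h(s)=\int e^{isx}h(x)\,dx$, and $\|h\|_{H^\alpha}^2=(2\pi)^{-1}\int\br{s}^{2\alpha}|\F h(s)|^2ds$. A \emph{structure} is $\theta=(g,f,\phi_U,\phi_V)$, where $f$ is the density of $X$ and $\phi_U,\phi_V$ are the characteristic functions of the errors. Fix $\alpha\ge2$, $\beta>0$, $\gamma>3/2$ and $M\ge1$.

\begin{assumption}\label{a:regular}
(i) $X$, $U$ and $V$ are mutually independent, $\E U=\E V=0$, and $\E U^2,\E V^2\le M$.

(ii) $f$ vanishes outside $[-M,M]$, $\|f\|_{H^\alpha},\|g\|_{H^\alpha}\le M$, and $g'$ is $M$-Lipschitz.

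(iii) $V$ has a density bounded by $M$. For all real $s$ and $t$,
\[
|\phi_U(s)|\ge \br{s}^{-\beta}/M,\qquad |\phi_V(t)|\ge\br{t}^{-\gamma}/M.
\]
\end{assumption}

The support of $X$ is unknown, and the errors may be asymmetric. The bounds in (iii) are one-sided, so $U=0$ is allowed. The Fourier transforms of $f$ and $gf$ may have zeros. By the Cauchy--Schwarz inequality, (ii) implies that $f$, $f'$, $g$ and $g'$ are bounded by $M$.

\begin{assumption}\label{a:nonlinear}
There are points $x_0,x_1,x_2$, not necessarily distinct, with $f(x_j)\ge1/M$ and the following properties.

(i) $|g(x)-g(x_0)|\ge|x-x_0|^2/M$ whenever $f(x)>0$.

(ii) $|g(x)-g(x_1)|+|g'(x)-g'(x_1)|\ge|x-x_1|/M$ whenever $f(x)>0$.

(iii) $|g'(x_1)|\ge|g'(x_2)|+1/M$.
\end{assumption}

The points need not be known. Part (i) says that some level of $g$ is attained only once, and part (ii) says the same of some pair of level and slope. They exclude periodic $g$, for which shifts of $X$ by a period can be confused with measurement error. Part (iii) is the nonlinearity condition. Proposition \ref{prop:examples} below gives simple sufficient conditions.

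Let $\Theta$ be the set of structures that satisfy both assumptions, and suppose that it is nonempty. Constants $c,C>0$, and thresholds for ``large $n$,'' depend only on $(\alpha,\beta,\gamma,M)$. Define
\[
\Phi(s,t)=\int e^{isx+itg(x)}f(x)\,dx,\qquad \psi_\theta(s,t)=\phi_U(s)\phi_V(t)\Phi(s,t).
\]
Objects that belong to other structures $\tilde\theta$ or $\check\theta$ carry the same accent. The loss is
\[
D(\theta,\tilde\theta)=\|\tilde f-f\|_2+\|(\tilde g-g)f\|_2 .
\]
It controls the $L^2$ error of $\tilde g$ on any set where $f$ is bounded away from zero. We begin by recalling identification.

\begin{lemma}[Identification]\label{lem:id}
If $\theta,\tilde\theta\in\Theta$ and $\psi_\theta=\psi_{\tilde\theta}$, then $D(\theta,\tilde\theta)=0$.
\end{lemma}

This is in essence a special case of Gassiat, Le Corff and Leh\'ericy (2022). Appendix \ref{app:id} includes the short proof.

By independence, $\E e^{isW+itY}=\psi_\theta(s,t)$. Fubini's theorem then gives, for every integrable weight $\omega$,
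\begin{align}
\E\big[e^{isW}\,\F\omega(Y)\big]&=\phi_U(s)\int\omega(t)\phi_V(t)\Phi(s,t)\,dt,\label{eq:mU}\\
\E\big[e^{itY}\,\F\omega(W)\big]&=\phi_V(t)\int\omega(s)\phi_U(s)\Phi(s,t)\,ds.\label{eq:mV}
\end{align}
These are linear equations for $\phi_U(s)$ and $\phi_V(t)$. If $\omega=\overline{\Phi(s,\cdot)}/\phi_V$ on a window and $\omega=0$ elsewhere, then the coefficient of $\phi_U(s)$ in \eqref{eq:mU} is the integral of $|\Phi(s,\cdot)|^2$ over the window. The same holds for \eqref{eq:mV}. Our first theorem shows that these coefficients do not decay. Put $q=(1+1/(2M^2))^{1/3}>1$.

\begin{theorem}[Strength of the Restrictions]\label{thm:strength}
There are constants $c>0$ and $R_0\ge1$ such that each $\theta\in\Theta$ has a number $p\in[1/(2M),M]$ with the following property. For all $R\ge R_0$,
\begin{align}
\int_{|t|\le R/p}|\Phi(s,t)|^2dt&\ge c\qquad\text{if } R\le|s|\le qR,\label{eq:strongU}\\
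\int_{|s|\le R}|\Phi(s,t)|^2ds&\ge c\qquad\text{if } R/p\le|t|\le qR/p.\label{eq:strongV}
\end{align}
\end{theorem}

Appendix \ref{app:strength} contains the proof. Given $\Phi$, the values of $\phi_U$ on $|s|\le R$ and of $\phi_V$ on $|t|\le R/p$ thus determine both functions on ranges $q$ times as large.

\begin{remark}
Let $g(x)=x$ and $\phi_X=\F f$. Replace $\F\omega(Y)$ in \eqref{eq:mU} by $1$ and by $Y$, and eliminate $\phi_U(s)$. The result is $\E[(iY\phi_X(s)-\phi_X'(s))e^{isW}]=0$, which is the restriction of Kato, Sasaki and Ura (2018). Its coefficients are small at high frequencies when $f$ is smooth. We avoid this by letting the function of $Y$ depend on $s$. The gain $q>1$ comes from nonlinearity. Near a point $x$, the graph of $g$ links the frequencies with $s=-tg'(x)$. Passing from $s$ to $t$ at a flat point and back at a steep point raises the frequency.
\end{remark}

\section{Construction of the Estimator}\label{sec:construction}

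The weights just described are unknown, so we take them from a working structure $\check\theta\in\Theta$:
\[
\check\omega(s,t)=\frac{\overline{\check\Phi(s,t)}}{\check\phi_U(s)\check\phi_V(t)}.
\]
Let $N\ge1$ and $\eps>0$. For a continuous function $\Delta$ on $\R^2$, let $\|\Delta\|_{\check\theta}$ be the supremum, over $|s|,|t|\le N$ and $0\le\tau\le N$, of the three ratios
\begin{equation}\label{eq:stat}
\frac{|\Delta(s,t)|}{\min\{1,|s|+|t|+\eps\}},\qquad
\frac{|\int_{-\tau}^{\tau}\Delta(s,z)\check\omega(s,z)\,dz|}{1+\|\check\omega(s,\cdot)\|_{L^2[-\tau,\tau]}},\qquad
\frac{|\int_{-\tau}^{\tau}\Delta(z,t)\check\omega(z,t)\,dz|}{1+\|\check\omega(\cdot,t)\|_{L^2[-\tau,\tau]}}.
\end{equation}
This is a seminorm. The last two ratios measure violations of \eqref{eq:mU} and \eqref{eq:mV}. The denominator of the first makes it sensitive to the means of $W$ and $Y$. We also use the seminorm
\[
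Q_S(\Delta)=\Big(\int_{-S}^{S}\br{s}^{2\beta}\big(|\Delta(s,0)|^2+|\Delta(s,1/M)|^2\big)ds\Big)^{1/2}.
\]

We observe $n$ independent copies of $(W,Y)$. Set $N=\sqrt n$, $J=\lceil\log^2n\rceil$, and
\[
\eps=\frac{\log^2n}{\sqrt n},\qquad
T=\min\Big\{n^{1/(2\alpha+2\beta+1)},\ \big(\sqrt n/\log^3n\big)^{1/(\beta+\gamma)}\Big\}.
\]
Form $J$ disjoint blocks of $m=\lfloor n/J\rfloor$ observations. Let $\hat\psi_j$ be the empirical characteristic function of block $j$, and $\hat\psi$ that of the whole sample.

\begin{algorithm}\label{alg}${}$
\begin{enumerate}
\item Fix any $\hat\theta_0\in\Theta$.
\item For $j=1,\dots,J$, form the confidence set
\[
\mathcal C_j=\big\{\tilde\theta\in\Theta:\ \|\psi_{\tilde\theta}-\hat\psi_j\|_{\hat\theta_{j-1}}\le\eps\big\},
\]
and choose $\hat\theta_j\in\mathcal C_j$ using only blocks $1,\dots,j$. If $\mathcal C_j$ is empty, put $\hat\theta_j=\hat\theta_0$.
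\item Let $\hat\theta$ minimize $Q_T(\psi_{\tilde\theta}-\hat\psi)$ over $\tilde\theta\in\mathcal C_J$. If $\mathcal C_J$ is empty, put $\hat\theta=\hat\theta_0$.
\end{enumerate}
\end{algorithm}

The set $\Theta$ is compact (Lemma \ref{lem:low}) and the criteria are continuous. The minimum therefore exists, and all choices can be made measurably. No step divides by an empirical characteristic function.

\section{Properties of the Estimator}\label{sec:properties}

We first show that the tests accept the true structure. We then bound the error of every accepted structure. Finally, we show that the resulting rate cannot be improved.

\subsection{Size Control}

\begin{theorem}[Size Control]\label{thm:size}
For large $n$, $\ \inf_{\theta\in\Theta}\mathbb P_\theta(\theta\in\mathcal C_1\cap\dots\cap\mathcal C_J)\ge1-C/n$.
\end{theorem}

See Appendix \ref{app:size} for the proof.

\subsection{Bounds of Estimation Errors}

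For $\theta,\tilde\theta\in\Theta$, and with $p$ the number attached to $\theta$ in Theorem \ref{thm:strength}, define
\[
a=\frac{\tilde\phi_U}{\phi_U},\qquad b=\frac{\tilde\phi_V}{\phi_V},\qquad
e(R)=\max\Big\{\sup_{|s|\le R}|a(s)-1|,\ \sup_{|t|\le R/p}|b(t)-1|\Big\}.
\]
Given $\eta>0$, call $\tilde\theta$ \emph{$S$-accurate} for $\theta$ if $e(S)\le\eta$ and $D(\theta,\tilde\theta)S^{3/2}\le\eta$. An $S$-accurate structure is $R$-accurate for every $R\le S$.

\begin{theorem}[Stability]\label{thm:stability}
There are constants $\eta,c_*,S_*,C>0$ with the following property. Let $S$, $N$ and $\eps>0$ be any numbers with
\[
S\ge S_*,\qquad N\ge4MS,\qquad \eps S^{\beta+\max\{\gamma,2\}}\le c_*.
\]
Let $\theta,\tilde\theta,\check\theta\in\Theta$ and $\Delta=\psi_{\tilde\theta}-\psi_\theta$. If $\check\theta$ is $S$-accurate for $\theta$ and $\|\Delta\|_{\check\theta}\le2\eps$, then
\begin{equation}\label{eq:stability}
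D(\theta,\tilde\theta)\le C\big(S^{-\alpha}+\eps+Q_S(\Delta)\big),
\end{equation}
and $\tilde\theta$ is $qS$-accurate for $\theta$.
\end{theorem}

The proof is in Appendix \ref{app:stability}. Apart from $\eps$, the right side of \eqref{eq:stability} consists of the bias and the stochastic error of deconvolution with a \emph{known} error law and cutoff $S$. Ignorance of the error laws only limits how large $S$ can be. Iterating the theorem gives the upper bound.

\begin{theorem}[Upper Bound]\label{thm:upper}
For large $n$,
\[
\sup_{\theta\in\Theta}\E_\theta D(\theta,\hat\theta)^2\le CT^{-2\alpha}
\le C\Big\{n^{-2\alpha/(2\alpha+2\beta+1)}+\Big(\frac{\log^6n}{n}\Big)^{\alpha/(\beta+\gamma)}\Big\}.
\]
Moreover, with probability at least $1-C/n$, the set $\mathcal C_J$ contains $\theta$, and every $\tilde\theta\in\mathcal C_J$ satisfies $D(\theta,\tilde\theta)\le CT^{-\alpha}\log^2n$.
\end{theorem}

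Appendix \ref{app:upper} gives the proof. The second statement provides a uniformly valid confidence set whose radius is within a logarithmic factor of the estimation rate.

\subsection{Optimality}

Let $\mathcal R_n=\inf_{\hat g}\sup_{\theta\in\Theta}\E_\theta\|(\hat g-g)f\|_2^2$, where the infimum is over all estimators.

\begin{theorem}[Lower Bound]\label{thm:lower}
There is $M_0=M_0(\alpha,\beta,\gamma)$ such that, for $M\ge M_0$ and large $n$,
\[
\mathcal R_n\ge c\Big\{n^{-2\alpha/(2\alpha+2\beta+1)}+(n\log^3n)^{-\alpha/(\beta+\gamma)}\Big\}.
\]
The first term is a lower bound already on a subclass in which $f$, $\phi_U$ and $\phi_V$ are fixed.
\end{theorem}

This is proved in Appendix \ref{app:lower}. Theorems \ref{thm:upper} and \ref{thm:lower} together give the main result.

\begin{corollary}[Minimax Rate]
Let $M\ge M_0$. If $\gamma<\alpha+1/2$, then $\mathcal R_n\asymp n^{-2\alpha/(2\alpha+2\beta+1)}$. If $\gamma\ge\alpha+1/2$, then $n^{\alpha/(\beta+\gamma)}\mathcal R_n$ is bounded above and below by powers of $\log n$.
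\end{corollary}

\section{Practical Considerations}\label{sec:practical}

\subsection{Admissible Regression Functions and Errors}

Assumption \ref{a:nonlinear} covers the shapes most often used in applications.

\begin{proposition}[Sufficient Conditions for Assumption \ref{a:nonlinear}]\label{prop:examples}
Let $f$ be continuous, positive on a bounded open interval, and zero elsewhere. Let $I$ be the closure of that interval, and let $g\in C^2(\R)$. Assumption \ref{a:nonlinear} holds for all large $M$ in each of the following cases.

(a) $g'$ has no zero in $I$, and $g$ is not affine on $I$.

(b) $g$ has a unique maximizer, or a unique minimizer, $x^*$ in $I$, with $f(x^*)>0$ and $g''(x^*)\ne0$.
\end{proposition}

Appendix \ref{app:examples} has the proof. Admissible errors include Laplace and asymmetric Laplace laws, centered gamma laws with shape at least one, and their convolutions. For example, $\alpha=\beta=\gamma=2$ covers twice differentiable functions with Laplace errors. The minimax risk over that class is of order $n^{-4/9}$.

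\subsection{Tuning and Limitations}

Algorithm \ref{alg} takes $(\alpha,\beta,\gamma,M)$ as inputs, and we do not study adaptation to them. It searches a nonconvex set of functions, and we make no claim about computing time or finite-sample performance. The constants in Theorem \ref{thm:stability} come from compactness and are not explicit. The theory does not cover unbounded regressors, supersmooth errors such as normal errors, or regression errors that depend on $X$. The exponent $\alpha/(\beta+\gamma)$ shows that the smoothness of $V$ cannot be ignored, although it plays no role in the Fan--Truong rate.

\section{Conclusion}\label{sec:conclusion}

We have determined the minimax rate for errors-in-variables regression without side information under ordinary smooth errors. The rate is exact for $\gamma<\alpha+1/2$, where it equals the known-error rate, and exact up to logarithms otherwise. The method inverts tests of linear moment restrictions, as do Kato, Sasaki and Ura (2018). Two different slopes of the regression function let these restrictions carry information on the error laws from low frequencies to high ones. In this way the outcome supplies what a validation sample or a replicate would otherwise provide.

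\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Anderson, T. W. and H. Rubin (1949). Estimation of the parameters of a single equation in a complete system of stochastic equations. \emph{Annals of Mathematical Statistics} 20, 46--63.

Capitao-Miniconi, J., \'E. Gassiat and L. Leh\'ericy (2023). Support and distribution inference from noisy data. Preprint.

Chen, Y. (1997). Inverse scattering via Heisenberg's uncertainty principle. \emph{Inverse Problems} 13, 253--282.

Delaigle, A., P. Hall and A. Meister (2008). On deconvolution with repeated measurements. \emph{Annals of Statistics} 36, 665--685.

Fan, J. and Y. K. Truong (1993). Nonparametric regression with errors in variables. \emph{Annals of Statistics} 21, 1900--1925.

Gassiat, \'E., S. Le Corff and L. Leh\'ericy (2022). Deconvolution with unknown noise distribution is possible for multivariate signals. \emph{Annals of Statistics} 50, 303--323.

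Kato, K., Y. Sasaki and T. Ura (2018). Inference based on Kotlarski's identity. arXiv:1808.09375.

Kotlarski, I. (1967). On characterizing the gamma and the normal distribution. \emph{Pacific Journal of Mathematics} 20, 69--76.

Neumann, M. H. (1997). On the effect of estimating the error density in nonparametric deconvolution. \emph{Journal of Nonparametric Statistics} 7, 307--330.

Reiers{\o}l, O. (1950). Identifiability of a linear relation between variables which are subject to error. \emph{Econometrica} 18, 375--389.

Schennach, S. M. (2004). Nonparametric regression in the presence of measurement error. \emph{Econometric Theory} 20, 1046--1093.

Schennach, S. M. (2007). Instrumental variable estimation of nonlinear errors-in-variables models. \emph{Econometrica} 75, 201--239.

Schennach, S. M. and Y. Hu (2013). Nonparametric identification and semiparametric estimation of classical measurement error models without side information. \emph{Journal of the American Statistical Association} 108, 177--186.

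Stefanov, P. and G. Uhlmann (2009). Linearizing non-linear inverse problems and an application to inverse backscattering. \emph{Journal of Functional Analysis} 256, 2842--2866.

Tsybakov, A. B. (2009). \emph{Introduction to Nonparametric Estimation}. Springer.
\par}

\appendix
\section{Proofs of the Main Theorems}

For $\theta,\tilde\theta\in\Theta$, write $D=D(\theta,\tilde\theta)$ and $\Delta=\psi_{\tilde\theta}-\psi_\theta$. Note that $D\le C$. By the definitions,
\begin{equation}\label{eq:basic}
a(s)b(t)\tilde\Phi(s,t)-\Phi(s,t)=\frac{\Delta(s,t)}{\phi_U(s)\phi_V(t)}.
\end{equation}
The functions $\Phi$ and $\tilde\Phi$ are entire, and $(\tilde\Phi-\Phi)(\cdot,t)$ is the Fourier transform of
\begin{equation}\label{eq:split}
(\tilde f-f)e^{it\tilde g}+f\,(e^{it\tilde g}-e^{itg}).
\end{equation}
This function vanishes outside $[-M,M]$. Hence
\begin{equation}\label{eq:lip}
|\tilde\Phi-\Phi|\le CD\br{t}\ \text{ on }\R^2,\qquad |\tilde\Phi-\Phi|\le CDe^{C(|s|+|t|)}\ \text{ on }\mathbb C^2.
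\end{equation}
Assumption \ref{a:nonlinear}(i) has the following consequence.
\begin{quote}
\textbf{(K)} Let $\zeta\ge0$ be continuous with $\zeta(g(x_0))>0$. As the support of $\zeta$ shrinks to $\{g(x_0)\}$, the support of the probability density $\zeta(g)f/\int\zeta(g)f$ shrinks to $\{x_0\}$.
\end{quote}
The next lemma is proved in Appendix \ref{app:low}, without using any of the theorems. Its constants $c_L$ and $C_L$ may also depend on $L\ge1$.

\begin{lemma}[Compactness and Low Frequencies]\label{lem:low}
(i) $\Theta$ is compact under locally uniform convergence of $f,g,g',\phi_U,\phi_V$.

(ii) For all $\theta\in\Theta$ and all real $z$ with $|z|\le L$,
\[
\max_{|t|\le1/M}|\Phi(z,t)|\ge c_L>0,\qquad \max_{|s|\le1/M}|\Phi(s,z)|\ge c_L.
\]
Also, $|\Phi(z,0)|,|\Phi(0,z)|\ge1/2$ for $|z|\le1/M$.

(iii) If $\Delta_k\to0$ pointwise along a sequence of pairs in $\Theta$, then $D_k\to0$.

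(iv) If $|\Delta|\le2\eps$ on $[-2ML,2ML]^2$, then $e(L)\le C_L(D+\eps)$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:strength} (Strength of the Restrictions)}\label{app:strength}

\begin{proof}
Let $p=(|g'(x_1)|+|g'(x_2)|)/2\in[1/(2M),M]$. Assumption \ref{a:nonlinear}(iii) gives $|g'(x_1)|\ge q^3p$ and $|g'(x_2)|\le p/q^3$. Since $f$ and $g'$ are $M$-Lipschitz, there is a constant $\rho>0$ such that, with $I_j=[x_j-\rho,x_j+\rho]$,
\[
f\ge 1/(2M)\text{ on }I_1\cup I_2,\qquad |g'|\ge q^2p\text{ on }I_1,\qquad |g'|\le p/q^2\text{ on }I_2 .
\]

\emph{Step 1: a band-limited approximation.} Fix a Schwartz function $k$ such that $\F k=1$ on $[-1/q,1/q]$ and $\F k=0$ outside $[-1,1]$. Let $\zeta$ be a translate of a fixed smooth bump function, and let $h$ be a real function with a $C$-Lipschitz derivative. Suppose that $|\xi|\le C\tau$ and that $|\xi h'|\le\tau/q$ on the support of $\zeta$. Put
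\[
w=\zeta e^{-i\xi h},\qquad w_\tau(y)=\int w(y-z/\tau)k(z)\,dz .
\]
By Taylor's theorem, $w(y-z/\tau)=w(y)e^{i\xi h'(y)z/\tau}+O((|z|+z^2)/\tau)$ uniformly in $y$. Therefore
\begin{equation}\label{eq:lowpass}
w_\tau(y)=w(y)\,\F k(\xi h'(y)/\tau)+O(1/\tau)=w(y)+O(1/\tau).
\end{equation}
By Plancherel's theorem, $w_\tau=\F\omega$ for some $\omega$ supported in $[-\tau,\tau]$ with $\|\omega\|_2\le C$.

\emph{Step 2: proof of \eqref{eq:strongV}.} Take $h=g$, $\xi=t$, $\tau=R$, and $\zeta\ge0$ supported in $I_2$. Then $|tg'|\le R/q$ on $I_2$, so Step 1 applies. We obtain
\[
\int_{-R}^{R}\Phi(s,t)\omega(s)\,ds=\E\big[e^{itg(X)}w_\tau(X)\big]=\int\zeta f+O(1/R).
\]
Since $\int\zeta f\ge c$, the Cauchy--Schwarz inequality gives \eqref{eq:strongV} for large $R$.

\emph{Step 3: proof of \eqref{eq:strongU}.} Let $h$ be the inverse of $g|_{I_1}$, extended affinely to a $C^1$ function on $\R$. Then $|h'|\le1/(q^2p)$, and $h'$ is $C$-Lipschitz. Take $\xi=s$ and $\tau=R/p$, so that $|sh'|\le\tau/q$. Let $\zeta\ge0$ be a bump centered at $g(x_1)$, with a small constant radius $\rho'<\rho/(2M)$ to be chosen. With $\varphi(x)=x-h(g(x))$, \eqref{eq:lowpass} gives
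\[
\int_{-\tau}^{\tau}\Phi(s,t)\omega(t)\,dt=\int e^{is\varphi(x)}\zeta(g(x))f(x)\,dx+O(1/R).
\]
On $I_1$ we have $\varphi=0$, so $I_1$ contributes at least $c$ to the last integral.

The remaining amplitude $A=\zeta(g)f\,1_{\R\setminus I_1}$ is $C^1$, because $\zeta(g)$ vanishes near the endpoints of $I_1$. Where $A\ne0$, Assumption \ref{a:nonlinear}(ii) gives $|g'(x)-g'(x_1)|\ge\rho/M-\rho'$. At such points,
\[
\varphi'(x)=1-h'(g(x))g'(x)=\frac{g'(x_1)-g'(x)}{g'(x_1)}+O(\rho').
\]
Choose $\rho'$ so small that $|\varphi'|\ge\rho/(2M^2)$ there. Since $\varphi'$ is $C$-Lipschitz, the function $A/\varphi'$, extended by zero, is $C$-Lipschitz and supported in $[-M,M]$. Integration by parts gives $|\int e^{is\varphi}A|\le C/|s|\le C/R$. The Cauchy--Schwarz inequality now yields \eqref{eq:strongU} for large $R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:size} (Size Control)}\label{app:size}

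\begin{proof}
Condition on the blocks before $j$, so that $\check\theta=\hat\theta_{j-1}$ is fixed. Evaluated at $\hat\psi_j-\psi_\theta$, each ratio in \eqref{eq:stat} is the modulus of a centered average of $m$ i.i.d.\ complex variables. We check that these variables have second moment at most $C$ and modulus at most $C/\eps$.

For the first ratio, the variable is $(e^{isW+itY}-1)/\min\{1,|s|+|t|+\eps\}$. Both bounds hold because $\E(W^2+Y^2)\le C$. For the second ratio, the variable is $e^{isW}\F\omega(Y)/(1+\|\omega\|_2)$ with $\omega=\check\omega(s,\cdot)1_{[-\tau,\tau]}$. Its modulus is at most $\sqrt{2N}\le C/\eps$. The density of $Y$ is bounded by $M$, so its second moment is at most $2\pi M$ by Plancherel's theorem. The third ratio is symmetric, since the density of $W$ is also bounded by $M$.

By Bernstein's inequality, a given ratio exceeds $\eps/2$ with probability at most $4e^{-cm\eps^2}\le4e^{-c'\log^2n}$. With probability at least $1-C/n$, all observations satisfy $|W|+|Y|\le n$. On $[-N,N]^2$, the function $\check\omega$ and its first derivatives are bounded by $n^C$. On that event, therefore, the ratios are H\"older continuous in $(s,t,\tau)$ with exponent $1/2$ and constant $n^C$. A fixed grid of polynomially many points then approximates their suprema within $\eps/2$. A union bound over the grid and over $j$ finishes the proof.
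\end{proof}

\subsection{Proof of Theorem \ref{thm:stability} (Stability)}\label{app:stability}

We first bound the error in $\phi_U$ and $\phi_V$ in terms of $D$. Put $\delta(R)=DR^{3/2}+\eps R^{\beta+\gamma}$.

\begin{lemma}[Propagation]\label{lem:prop}
There are constants $\eta,c_0\in(0,1)$ and $C$ with the following property. Suppose that $\check\theta$ is $S$-accurate for $\theta$, $N\ge4MS$, and $\|\Delta\|_{\check\theta}\le2\eps$. If $R_0\le R\le S$ and $\delta(R)\le c_0$, then $e(qR)\le C\delta(R)$.
\end{lemma}

\begin{proof}
We first show that, for a small enough constant $\eta$ and $R_0\le R\le S$,
\begin{equation}\label{eq:step}
e(R)\le\eta\ \text{ and }\ \delta(R)\le\eta\quad\Longrightarrow\quad e(qR)\le q\,e(R)+C_1\delta(R).
\end{equation}
The constants in this part do not depend on $\eta$.

Fix $s$ with $R<|s|\le qR$. Integrals and $L^2$ norms are taken over $|t|\le R/p$. By \eqref{eq:strongU}, $Z=\|\Phi(s,\cdot)\|\ge c$. Let $\nu(t)=\overline{\check\Phi(s,t)}\,\phi_V(t)/\check\phi_V(t)$. By \eqref{eq:lip} and the accuracy of $\check\theta$, we have $\|\check\Phi-\Phi\|\le C\eta$ and $|\phi_V/\check\phi_V-1|\le2\eta$. Hence $\|\nu-\overline\Phi\|\le C\eta Z$, and
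\[
\|\nu\|\le(1+C\eta)Z,\qquad |I|\ge(1-C\eta)Z^2,\qquad\text{where } I=\int\Phi\nu .
\]
Multiply \eqref{eq:basic} by $\nu=\check\phi_U(s)\phi_V\check\omega$ and integrate:
\[
a(s)\int b\tilde\Phi\nu-I=\frac{\check\phi_U(s)}{\phi_U(s)}\int\Delta\check\omega .
\]
By \eqref{eq:stat}, the right side has modulus at most
\[
2\eps\,|\phi_U(s)|^{-1}\big(1+\|\nu/\phi_V\|\big)\le C\eps R^{\beta+\gamma}Z.
\]
By \eqref{eq:lip}, we also have $\|b\tilde\Phi-\Phi\|\le e(R)Z+CDR^{3/2}$. Division by $I$ gives $a(s)(1+z)=1+z'$, where
\[
|z|\le(1+C\eta)e(R)+CDR^{3/2}\le C\eta,\qquad |z'|\le C\eps R^{\beta+\gamma}.
\]
Thus $|a(s)-1|=|z'-z|/|1+z|\le(1+C\eta)e(R)+C\delta(R)$.

For $R/p<|t|\le qR/p$, integrate over $|s|\le R$ instead, and use \eqref{eq:strongV} and the third ratio in \eqref{eq:stat}. This gives the same bound for $|b(t)-1|$. Choosing $\eta$ with $1+C\eta\le q$ proves \eqref{eq:step}.

For $R_0\le R\le qR_0$, Lemma \ref{lem:low}(iv) with $L=q^2R_0\le2R_0$ gives $e(qR)\le C_2\delta(R)$. Set
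\[
C_3=\max\{1,\ C_2,\ C_1/(1-q^{-1/2})\},\qquad c_0=\eta/C_3.
\]
We prove $e(qR)\le C_3\delta(R)$ by induction over the intervals $(q^jR_0,q^{j+1}R_0]$. Since $\beta+\gamma>3/2$, the induction hypothesis gives $e(R)\le C_3\delta(R/q)\le C_3q^{-3/2}\delta(R)\le\eta$. Then \eqref{eq:step} gives $e(qR)\le(C_3q^{-1/2}+C_1)\delta(R)\le C_3\delta(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
Take $\eta$ and $c_0$ from Lemma \ref{lem:prop}. We first prove \eqref{eq:stability} with $S_*=R_0$ and $c_*=c_0/2$. If it fails for every $C$, then there is a sequence of instances satisfying the hypotheses, with $D_k>0$ and
\begin{equation}\label{eq:contra}
S_k^{-\alpha}+\eps_k+Q_{S_k}(\Delta_k)=o(D_k).
\end{equation}
Since $D_k\le C$, we have $S_k\to\infty$ and $\eps_k\to0$. Hence $\Delta_k\to0$ pointwise, and $D_k\to0$ by Lemma \ref{lem:low}(iii).

Put $R_k=\min\{S_k,D_k^{-3/5}\}\to\infty$. Then $R_k^{-\alpha}=o(D_k)$ because $\alpha\ge2$. Also $\delta_k(R_k)\le D_k^{1/10}+c_0/2$. For large $k$, Lemma \ref{lem:prop} gives
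\begin{equation}\label{eq:growth}
e_k(R)\le C\big(D_kR^{3/2}+\eps_kR^{\beta+\gamma}\big),\qquad R_0\le R\le R_k .
\end{equation}

Pass to a subsequence along which $\theta_k$ and $\tilde\theta_k$ converge, together with their points from Assumption \ref{a:nonlinear}(i). Call the limit points $x_0$ and $\tilde x_0$. Since $D_k\to0$, the two limit structures have the same density $f$, the same regression function $g$ on $O=\{f>0\}$, and the same $\Phi$. Property (K) holds for $(f,g)$ at both $x_0$ and $\tilde x_0$.

\emph{Step 1: linearization.} Define
\[
\Psi_k=(\tilde\Phi_k-\Phi_k)/D_k,\qquad u_k=(a_k-1)/D_k,\qquad v_k=(b_k-1)/D_k .
\]
By \eqref{eq:lip} and Montel's theorem, we may assume that $\Psi_k\to\Psi$ locally uniformly on $\mathbb C^2$. By \eqref{eq:growth} and \eqref{eq:contra}, the functions $u_k$ and $v_k$ are locally bounded uniformly in $k$. Dividing \eqref{eq:basic} by $D_k$ shows that
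\[
(u_k(s)+v_k(t))\Phi(s,t)+\Psi(s,t)\to0\quad\text{locally uniformly on }\R^2 .
\]
Set $s=0$ and use $u_k(0)=0$. This shows that $v_k$ converges uniformly on $|t|\le1/M$. Lemma \ref{lem:low}(ii) then shows that $u_k$ converges locally uniformly, to a continuous function $u$. By symmetry, $v_k\to v$ locally uniformly. The limits satisfy
\begin{equation}\label{eq:linear}
(u(s)+v(t))\Phi(s,t)=-\Psi(s,t),\qquad |u(z)|+|v(z)|\le C\br{z}^{3/2},
\end{equation}
where the growth bound comes from \eqref{eq:growth}.

The first ratio in \eqref{eq:stat} gives $|\Delta_k(\eps_k,0)|,|\Delta_k(0,\eps_k)|\le4\eps_k^2$. Since $\Delta_k(0,0)=0$ and the second derivatives of $\Delta_k$ are bounded, $|\nabla\Delta_k(0,0)|\le C\eps_k$. The errors have mean zero, so $\nabla\Psi_k(0,0)=\nabla\Delta_k(0,0)/D_k\to0$. Restricting \eqref{eq:linear} to the two axes gives
\begin{equation}\label{eq:origin}
u(0)=u'(0)=v(0)=v'(0)=0 .
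\end{equation}

\emph{Step 2: $v=0$.} Let $\mathsf u$ and $\mathsf v$ be the tempered distributions with $\F\mathsf u=u$ and $\F\mathsf v=v$. For $\chi,\zeta\in C_c^\infty(\R)$, define the continuous functions $\chi_u(x)=\mathsf u[\chi(x+\cdot)]$ and $\zeta_v(y)=\mathsf v[\zeta(y+\cdot)]$. Multiply \eqref{eq:linear} by $\F^{-1}\chi(s)\,\F^{-1}\zeta(t)$ and integrate. Since $|\Psi_k|\le C\br t$ on $\R^2$, dominated convergence gives
\begin{equation}\label{eq:weak}
\int\big[\chi_u\,\zeta(g)+\chi\,\zeta_v(g)\big]f
=-\lim_k\frac1{D_k}\int\chi\,\big[\zeta(\tilde g_k)\tilde f_k-\zeta(g_k)f_k\big].
\end{equation}

Let $y_-=\inf_Og$ and $y_+=\sup_Og$. Take $\chi$ supported in $O$, and $\zeta$ supported outside $[y_-,y_+]$. Both $g_k$ and $\tilde g_k$ tend to $g$ uniformly on the support of $\chi$, so the right side of \eqref{eq:weak} is zero. Also $\zeta(g)f=0$. As $\chi$ is arbitrary, $\zeta_v(g(x))=0$ for $x\in O$, and hence $\zeta_v(y_\pm)=0$.

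The equality at $y_+$ shows that $\mathsf v$ vanishes on $(0,\infty)$. The equality at $y_-$ shows that it vanishes on $(-\infty,0)$. The Fourier transform of a distribution supported at the origin is a polynomial. By \eqref{eq:linear}, this polynomial has degree at most one, and by \eqref{eq:origin} it is zero.

\emph{Step 3: $u=0$.} Let $\chi\ge0$ be supported away from $x_0$. Let $\zeta\ge0$ satisfy $\zeta(g(x_0))>0$ and have support close enough to $g(x_0)$. Assumption \ref{a:nonlinear}(i) for $\theta_k$ then gives $\chi\,\zeta(g_k)f_k\equiv0$ for large $k$. Since $v=0$, \eqref{eq:weak} yields $\int\chi_u\,\zeta(g)f\le0$. By (K), $\chi_u(x_0)\le0$. Thus $\mathsf u$ is nonpositive on all nonnegative test functions supported away from the origin.

Now repeat this argument at $\tilde x_0$. This time $\chi\,\zeta(\tilde g_k)\tilde f_k\equiv0$, so $\mathsf u$ is nonnegative on the same test functions. These functions span $C_c^\infty(\R\setminus\{0\})$. Hence $\mathsf u$ is supported at the origin, and $u=0$ as in Step 2. We have shown that
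\begin{equation}\label{eq:small}
e_k(L)=o(D_k)\quad\text{for every fixed }L .
\end{equation}

\emph{Step 4: the contradiction.} Since $|\tilde g-g|\le2M$, we have $|e^{i\tilde g/M}-e^{ig/M}|\ge c|\tilde g-g|$. By \eqref{eq:split} and Plancherel's theorem,
\[
D_k\le C\sum_{t\in\{0,1/M\}}\|(\tilde\Phi_k-\Phi_k)(\cdot,t)\|_2 .
\]
The space $H^\alpha$ is a Banach algebra. So $\|fe^{itg}\|_{H^\alpha}\le C$ for these two values of $t$, uniformly over $\Theta$. The frequencies $|s|>R_k$ therefore contribute at most $CR_k^{-\alpha}$. For $|s|\le R_k$, write \eqref{eq:basic} as $\tilde\Phi-\Phi=\Delta/(\phi_U\phi_V)-(ab-1)\tilde\Phi$. This gives
\[
D_k\le C\Big\{R_k^{-\alpha}+Q_{S_k}(\Delta_k)+\max_{t\in\{0,1/M\}}\sup_{|s|\le R_k}\br{s}^{-\alpha}|a_k(s)b_k(t)-1|\Big\}.
\]

Fix $L\ge R_0$. For these $t$ we have $|b_k(t)|\le C$ and $|t|\le L/p_k$, so $|a_k(s)b_k(t)-1|\le Ce_k(\max\{|s|,L\})$. For $L\le|s|\le R_k$, \eqref{eq:growth} gives
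\[
\br{s}^{-\alpha}e_k(|s|)\le C\big(D_kL^{-1/2}+\eps_k|s|^{\beta+\gamma-\alpha}\big)\le C\big(D_kL^{-1/2}+\eps_k+S_k^{-\alpha}\big).
\]
The last step uses $\eps_kS_k^{\beta+\gamma}\le1$. With \eqref{eq:contra} and \eqref{eq:small}, we obtain $D_k\le CL^{-1/2}D_k+o(D_k)$, where $C$ does not depend on $L$. This is impossible for large $L$, and \eqref{eq:stability} follows.

\emph{Step 5: accuracy.} We have $Q_S(\Delta)\le C\eps S^{\beta+1/2}$. Hence \eqref{eq:stability} gives
\[
\delta(S)\le C\big(S^{-1/2}+\eps S^{\beta+\max\{\gamma,2\}}\big)\le C\big(S_*^{-1/2}+c_*\big).
\]
Increasing $S_*$ and decreasing $c_*$ does not affect \eqref{eq:stability}, and it makes $\delta(S)$ as small as we wish. Lemma \ref{lem:prop} then gives $e(qS)\le\eta$. Also $D(qS)^{3/2}\le q^{3/2}\delta(S)\le\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper} (Upper Bound)}\label{app:upper}

\begin{proof}
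We have $T\to\infty$, $T\le n^{1/5}$, and $\eps T^{\beta+\gamma}\le1/\log n$. Moreover, $\eps T^{\beta+2}\to0$ because $2\beta+4<2\alpha+2\beta+1$. For large $n$, Theorem \ref{thm:stability} therefore applies to every $S\in[S_*,T]$.

Work on the event of Theorem \ref{thm:size}. By the triangle inequality, $\|\psi_{\tilde\theta}-\psi_\theta\|_{\hat\theta_{j-1}}\le2\eps$ for all $\tilde\theta\in\mathcal C_j$. Since $\eps\to0$ and $N\to\infty$, Lemma \ref{lem:low}(iii) shows that $D(\theta,\hat\theta_1)\to0$ uniformly on this event. By Lemma \ref{lem:low}(iv), $\hat\theta_1$ is then $S_*$-accurate for large $n$.

By Theorem \ref{thm:stability} and induction, $\hat\theta_j$ is $\min\{q^{j-1}S_*,T\}$-accurate. Since $J\ge\log^2n$, the structure $\hat\theta_{J-1}$ is $T$-accurate. As $\eps\le T^{-\alpha}$ for large $n$, \eqref{eq:stability} gives
\[
D(\theta,\tilde\theta)\le C\big(T^{-\alpha}+Q_T(\psi_{\tilde\theta}-\psi_\theta)\big)\qquad\text{for all }\tilde\theta\in\mathcal C_J .
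\]
The statement on $\mathcal C_J$ follows from $Q_T(\psi_{\tilde\theta}-\psi_\theta)\le C\eps T^{\beta+1/2}\le CT^{-\alpha}\log^2n$.

Since $\theta\in\mathcal C_J$, the minimizer satisfies $Q_T(\psi_{\hat\theta}-\psi_\theta)\le2Q_T(\hat\psi-\psi_\theta)$. Finally,
\[
\E Q_T(\hat\psi-\psi_\theta)^2\le CT^{2\beta+1}/n\le CT^{-2\alpha}.
\]
The complementary event adds at most $C/n\le CT^{-2\alpha}$ to the risk.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower} (Lower Bound)}\label{app:lower}

\begin{proof}
\emph{Step 1: common setup.} Fix a density $f=f_1+f_2$, where $f_1,f_2\ge0$ are Gevrey functions of order two. Let $f_1$ be supported in $[-1,2]$ and equal to a positive constant on $[0,1]$. Let $f_2$ be supported in $[3,4]$, with $f_2(7/2)>0$. Such functions arise by convolving indicators with the standard mollifier. Their Fourier transforms, and the first four derivatives of these, are bounded by $CG(s)$, where $G(s)=e^{-c\sqrt{|s|}}$.

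Fix $g_0\in C_c^\infty((2,5))$ with $g_0(x)=x$ on $[3,4]$. Let $\Lambda$ be large and put $\lambda=\Lambda^{-\alpha}$. We use $g=g_0+r$, where $r$ is smooth, supported in $[-2,3]$, and satisfies $\|r^{(j)}\|_\infty\le C_j\lambda\Lambda^j$ for each $j$. Then $\|r\|_{H^\alpha}\le C$ by interpolation, $|r''|\le C$, and $|r|+|r'|\le1/2$. For large $M$, Assumption \ref{a:nonlinear} holds with $x_0=x_1=7/2$ and $x_2=1/2$.

Let
\[
\phi_U(s)=\tfrac12(1+s^2)^{-\beta/2}+\tfrac12(1+|s|)e^{-|s|},
\]
and define $\phi_V$ in the same way with $\gamma$. Each law is an equal mixture of a symmetrized gamma law and the density $(2/\pi)(1+u^2)^{-2}$. The density of $V$ is bounded because $\gamma>1$. So Assumption \ref{a:regular} holds for large $M$. The first two derivatives of $\phi_U$ and $\phi_V$ are $O(\br s^{-\beta})$ and $O(\br t^{-\gamma})$, respectively.

With these errors, the density of $(W,Y)$ is at least $c(1+w^2)^{-2}(1+y^2)^{-2}$. Suppose that $\theta$ has these errors and that $\tilde\theta\in\Theta$ satisfies $\Delta=\phi_U\phi_VE$. By Plancherel's theorem, the $\chi^2$ divergence for one observation satisfies
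\begin{equation}\label{eq:chi}
\chi^2(P_{\tilde\theta},P_\theta)\le C\sum_{0\le j,l\le2}\iint\br s^{-2\beta}\br t^{-2\gamma}\,|\partial_s^j\partial_t^lE|^2\,ds\,dt .
\end{equation}
We use the inequality $\int\min(dP,dQ)\ge\frac12(1+\chi^2(P,Q))^{-1}$ (Tsybakov, 2009, Lemmas 2.6 and 2.7). If \eqref{eq:chi} is at most $C/n$, then every test between $P_\theta^{\otimes n}$ and $P_{\tilde\theta}^{\otimes n}$ has error probabilities summing to at least a constant $c>0$.

\emph{Step 2: the first term.} Let $\Lambda=\lceil n^{1/(2\alpha+2\beta+1)}\rceil$ and $k=\lceil\beta\rceil$. Fix a nonzero real $\zeta\in C_c^\infty((0,1))$, and let $d(j)$ be the binary digit sum of $j$. For $\sigma\in\{-1,1\}^\Lambda$, put
\[
r_\sigma(x)=\lambda\sum_{l=0}^{\Lambda-1}\sigma_l\sum_{j=0}^{2^k-1}(-1)^{d(j)}\zeta\big(2^k(\Lambda x-l)-j\big).
\]
The classical Prouhet--Thue--Morse signs satisfy
\[
\Pi(z):=\sum_{j<2^k}(-1)^{d(j)}e^{ijz}=\prod_{h=0}^{k-1}(1-e^{i2^hz}),
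\]
which has a zero of order $k$ at the origin. Flipping one sign $\sigma_l$ gives, with $z=s/(2^k\Lambda)$,
\[
E(s,t)=\pm\frac{2if(0)}{2^k\Lambda}\;e^{isl/\Lambda}\,\Pi(z)\int e^{izx}\sin(t\lambda\zeta(x))\,dx .
\]

The factor $e^{isl/\Lambda}\Pi(z)$ and its first two derivatives in $s$ are bounded by $C\min\{1,\br s/\Lambda\}^k\le C(\br s/\Lambda)^\beta$. By Plancherel's theorem, the integral factor and its derivatives appearing in \eqref{eq:chi} have squared $L^2(ds)$ norm at most $C\Lambda\lambda^2\br t^2$. Since $\gamma>3/2$,
\[
\chi^2\le C\Lambda^{-2\beta-1}\lambda^2\int\br t^{2-2\gamma}dt\le C/n .
\]
On the cell $[l/\Lambda,(l+1)/\Lambda]$, the two values of $\sigma_l$ are separated by $c\lambda^2/\Lambda$ in squared loss. Average over $\sigma$ and apply the testing bound to each of the $\Lambda$ cells, as in Assouad's lemma. This gives $\mathcal R_n\ge c\lambda^2$, which is the first term. Only $g$ was varied.

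\emph{Step 3: two structures for the second term.} Now let $B=\log^3n$, $\Lambda=(nB)^{1/(2\beta+2\gamma)}$, and $K=\lceil\gamma\rceil+1$. Let $r_\pm(x)$ be $\pm\lambda\cos(\Lambda x)$ times a fixed smooth cutoff that equals one on $[-1,2]$. Then $\|(g_+-g_-)f\|_2^2\ge c\lambda^2$.

Fix a real, even, smooth function $\kappa$ that equals one on $[-1,1]$ and is supported in $[-2,2]$. Put
\[
a(s)=\exp\Big\{i\pi\sum_{k\text{ odd},\,|k|\le K}\operatorname{sgn}(k)\,\kappa\Big(\frac{s-k\Lambda}{B}\Big)\Big\}.
\]
Then $|a|=1$ and $a(-s)=\overline{a(s)}$, and the derivatives of $a$ are bounded uniformly in $n$. For large $n$,
\begin{equation}\label{eq:bands}
a(s)=(-1)^k\quad\text{whenever }|s+k\Lambda|\le B\text{ and }|k|\le K.
\end{equation}

The function $a-1$ is supported on a set of measure at most $CB$ inside $\{|s|\ge\Lambda/2\}$. On that set, each derivative of $\phi_U$ is $O(\Lambda^{-\beta})$. Hence $\F^{-1}[(a-1)\phi_U]$ is real and bounded by $CB\Lambda^{-\beta}(1+u^2)^{-2}$. Since $B\Lambda^{-\beta}\to0$, adding it to the density of $U$ leaves that density positive. Since $a=1$ near zero, the mass, mean and variance are unchanged. Thus
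\[
\theta=(g_+,f,\phi_U,\phi_V)\qquad\text{and}\qquad\tilde\theta=(g_-,f,a\phi_U,\phi_V)
\]
both belong to $\Theta$.

\emph{Step 4: their divergence.} Expand $e^{iz\cos x}=\sum_kc_k(z)e^{ikx}$. Parseval's identity gives $\sum_k|c_k^{(l)}(z)|^2\le1$. For $l\le2$, the Taylor polynomial in $z$ of degree $K-2$ of $(i\cos x)^le^{iz\cos x}$ is a trigonometric polynomial of degree at most $K$. Therefore
\begin{equation}\label{eq:tail}
\sum_{|k|>K}|c_k^{(l)}(z)|^2\le\min\{1,|z|\}^{2K-2},\qquad l=0,1,2 .
\end{equation}
Since $\cos(x+\pi)=-\cos x$, we have
\[
\Phi_\pm(s,t)=\F f_2(s+t)+\sum_k(\pm1)^kc_k(\lambda t)\F f_1(s+k\Lambda).
\]
Hence
\[
E=a\Phi_--\Phi_+=(a(s)-1)\F f_2(s+t)+\sum_k\big((-1)^ka(s)-1\big)c_k(\lambda t)\F f_1(s+k\Lambda).
\]
We bound three contributions to \eqref{eq:chi}.

For the first summand, $\int\br t^{-2\gamma}G(s+t)^2dt\le C\br s^{-2\gamma}$. Integrating over the support of $a-1$ gives at most $CB\Lambda^{-2\beta-2\gamma}=C/n$.

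For $|k|\le K$, the $k$th term vanishes on $|s+k\Lambda|\le B$ by \eqref{eq:bands}. These terms contribute at most $Ce^{-c\sqrt B}=o(1/n)$.

For $|k|>K$, use the Cauchy--Schwarz inequality with
\[
\sum_kG(s+k\Lambda)\le C,\qquad \int\br s^{-2\beta}G(s+k\Lambda)\,ds\le C\Lambda^{-2\beta}.
\]
By \eqref{eq:tail} and $K-1\ge\gamma$, these terms contribute at most
\[
C\Lambda^{-2\beta}\int\br t^{-2\gamma}\min\{1,\lambda|t|\}^{2K-2}dt\le C\Lambda^{-2\beta}\lambda^{2\gamma-1}\le C\Lambda^{-2\beta-2\gamma}.
\]
The last step uses $\alpha(2\gamma-1)\ge2\gamma$.

In total, $\chi^2\le C/n$. The testing bound gives $\mathcal R_n\ge c\lambda^2=c(n\log^3n)^{-\alpha/(\beta+\gamma)}$.
\end{proof}

\section{Additional Proofs}

\subsection{Proof of Lemma \ref{lem:id} (Identification)}\label{app:id}

\begin{proof}
We first show that, for every $\theta\in\Theta$ and $z\in\mathbb C$,
\begin{equation}\label{eq:slices}
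\Phi(\cdot,z)\not\equiv0\qquad\text{and}\qquad\Phi(z,\cdot)\not\equiv0 .
\end{equation}
The first function is the Fourier transform of $e^{izg}f\not\equiv0$. If the second vanished identically, then $\int e^{izx}\zeta(g(x))f(x)\,dx=0$ for all $\zeta\in C_c^\infty(\R)$. Property (K) would give $e^{izx_0}=0$, which is impossible.

Now let $\psi_\theta=\psi_{\tilde\theta}$, so that $\Phi=ab\tilde\Phi$ on $\R^2$. For each real $t$, the meromorphic function $\Phi(\cdot,t)/(b(t)\tilde\Phi(\cdot,t))$ agrees with $a$ on $\R$ outside a discrete set. It therefore does not depend on $t$. For any $z\in\mathbb C$, \eqref{eq:slices} and analyticity provide a real $t$ with $\Phi(z,t)\tilde\Phi(z,t)\ne0$. So this extension of $a$ has neither zeros nor poles.

It follows that $\Phi(\cdot,0)$ and $\tilde\Phi(\cdot,0)$ have the same zeros, with multiplicity. Both are entire of exponential type. Hadamard's factorization theorem gives $a(s)=e^{A_0+A_1s}$ for some complex $A_0,A_1$. Since $a(0)=1$ and $a'(0)=0$, we get $a=1$. The same argument gives $b=1$. Hence $\Phi=\tilde\Phi$. Comparing values and $t$-derivatives at $t=0$ gives $f=\tilde f$ and $gf=\tilde gf$.
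\end{proof}

\subsection{Proof of Lemma \ref{lem:low} (Compactness and Low Frequencies)}\label{app:low}

\begin{proof}
(i) The five functions are uniformly bounded and uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, every sequence has a locally uniformly convergent subsequence. The Sobolev bounds pass to the limit by weak compactness. The error laws are tight and have uniformly integrable first moments, so the limit laws have mean zero and variance at most $M$. The bounds $\mathbb P(V\in I)\le M|I|$ for open intervals $I$, and the lower bounds on $|\phi_U|$ and $|\phi_V|$, are also preserved.

Along a further subsequence, the points of Assumption \ref{a:nonlinear} converge. If $f(x)>0$, then $f_k(x)>0$ for large $k$. So the inequalities of Assumption \ref{a:nonlinear} hold in the limit.

(ii) Both maxima are continuous in $(\theta,z)$. They are positive by \eqref{eq:slices} and analyticity. Compactness of $\Theta\times[-L,L]$ gives $c_L$. For $|z|\le1/M$, the real parts of $\Phi(z,0)$ and $\Phi(0,z)$ are at least $\cos1>1/2$.

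(iii) Every limit point of the sequence of pairs has $\psi_\theta=\psi_{\tilde\theta}$, and so has $D=0$ by Lemma \ref{lem:id}. The claim follows because $D$ is continuous on the compact set $\Theta^2$.

(iv) On $[-2ML,2ML]$, the functions $a$, $b$, $1/\phi_U$ and $1/\phi_V$ are bounded by $C_L$. By \eqref{eq:basic} and \eqref{eq:lip},
\[
|a(s)b(t)-1|\,|\Phi(s,t)|\le C_L(D+\eps)\qquad\text{on }[-2ML,2ML]^2 .
\]
Taking $s=0$ gives $|b(t)-1|\le C_L(D+\eps)$ for $|t|\le1/M$. Given $|s|\le2ML$, use (ii) to choose such a $t$ with $|\Phi(s,t)|\ge c_{2ML}$. Since $a-1=(ab-1)-a(b-1)$, we obtain $|a(s)-1|\le C_L(D+\eps)$. The bound for $b$ on $[-2ML,2ML]$ is symmetric. It suffices because $L/p\le2ML$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:examples} (Sufficient Conditions for Assumption \ref{a:nonlinear})}\label{app:examples}

\begin{proof}
(a) The derivative $g'$ has constant sign and is not constant. So there are interior points with $|g'(x_1)|>|g'(x_2)|$. Put $x_0=x_1$. Parts (i) and (ii) follow from $|g(x)-g(x_1)|\ge|x-x_1|\min_I|g'|$ and the boundedness of $I$.

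(b) Put $x_0=x_2=x^*$. Part (i) holds near $x^*$ by Taylor's theorem, and elsewhere by uniqueness and compactness. Take $x_1\ne x^*$ close to $x^*$. Then $g'(x_1)\ne0=g'(x_2)$, which gives (iii). The level $g(x_1)$ is attained at exactly one other point of $I$, and the slope there has the opposite sign. So the left side of (ii) vanishes only at $x_1$. Part (ii) holds near $x_1$ because $g'(x_1)\neq0$, and elsewhere by compactness.
\end{proof}

\end{document}
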